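\documentclass[12pt,leqno,fleqn]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prior}{Theorem}
\renewcommand{\theprior}{\Alph{prior}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Hn}{\mathbb H^n}

\title[Weak Type Bounds on Nilpotent Groups]{Weak Type Bounds for Ricci--Stein\\ Singular Integrals on Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Convolution with a homogeneous Calder\'on--Zygmund kernel on a nilpotent Lie group is bounded on $L^p$, $1<p<\infty$, whether or not the dilations are automorphisms (Ricci and Stein, 1987--88). We prove that these operators are all of weak type $(1,1)$ if and only if the dilations are automorphisms. On the Heisenberg group, with dilations $(rz,r^at)$, $a\neq2$, a given kernel is of weak type $(1,1)$ exactly when its integral in the central variable vanishes. For every other kernel, and for every nonzero Geller--Stein operator, the exact weak type endpoint is $L\log\log L$.
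\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected, simply connected nilpotent Lie group, identified with its Lie algebra $\mathfrak g=\R^d$. By \emph{dilations} on a vector space we mean maps which, in some basis, have the form
\[
\delta_rx=(r^{a_1}x_1,\dots,r^{a_d}x_d),\qquad a_i>0 .
\]
The homogeneous dimension is $Q=\sum a_i$, and $|x|$ is a gauge, smooth and positive off the origin, with $|\delta_rx|=r|x|$. Call $K$ a \emph{standard kernel} if it is smooth off the origin, $K(\delta_rx)=r^{-Q}K(x)$, and $\int_{1<|x|<2}K=0$. Our subject is the behavior near $L^1$ of
\[
T_Kf(x)=\textup{p.v.}\int_Gf(y)K(y^{-1}x)\,dy,\qquad
Mf(x)=\sup_{r>0}r^{-Q}\int_{|y^{-1}x|<r}|f(y)|\,dy .
\]
When the $\delta_r$ are automorphisms of $G$, Calder\'on--Zygmund theory applies, and both operators are of weak type $(1,1)$; see \cite[Chaps.~I and XIII]{Stein}. Ricci and Stein found that the $L^p$ theory needs no relation at all between the dilations and the group law.

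\begin{prior}[\cite{RS1,RS2}; see also \cite{ChristStrong}]\label{t:RS}
For any dilations and any standard kernel $K$, the operators $T_K$ and $M$ are bounded on $L^p(G)$, $1<p<\infty$.
\end{prior}

The Euclidean counterparts of these operators are singular integrals with polynomial phases, and Chanillo and Christ \cite{CC} proved that those are of weak type $(1,1)$. To our knowledge, the corresponding question on the group has remained open. Our first result answers it, for all groups and all dilations.

\begin{theorem}\label{t:main}
These conditions are equivalent.
\begin{enumerate}
\item Every $\delta_r$ is an automorphism of $G$.
\item $M$ is of weak type $(1,1)$.
\item $T_K$ is of weak type $(1,1)$ for every standard kernel $K$.
\end{enumerate}
\end{theorem}

On the Heisenberg group we decide the question for each individual kernel. Write $\Hn=\R^{2n}\times\R$, with product
\[
(z,t)(z',t')=(z+z',\,t+t'+\tfrac12[z,z']),
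\]
where $[\cdot,\cdot]$ is the standard symplectic form. The dilations $\delta_r(z,t)=(rz,r^at)$, $a>0$, are automorphisms only for $a=2$. For a standard kernel put
\[
K^\flat(z)=\int_\R K(z,t)\,dt,\qquad z\neq0 .
\]

\begin{theorem}\label{t:heis}
Let $a\ne2$, and let $K$ be a standard kernel on $\Hn$. Then $T_K$ is of weak type $(1,1)$ if and only if $K^\flat\equiv0$.
\end{theorem}

For instance, of the $2n+1$ Euclidean Riesz kernels, acting by group convolution on $\Hn$, exactly one is of weak type $(1,1)$.

The remaining kernels behave like the singular Radon transforms
\[
S_\Omega f(z,t)=\textup{p.v.}\int_{\R^{2n}}f(\zeta,t-\tfrac12[\zeta,z])\,\Omega(z-\zeta)\,d\zeta ,
\]
where $\Omega$ is a standard kernel for the isotropic dilations of $\R^{2n}$. These were introduced by Geller and Stein, and are the model case for the theory of Phong and Stein \cite{PS86}.

\begin{prior}[\cite{GS,Grafakos}]
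The operator $S_\Omega$ is bounded on $L^p(\Hn)$, $1<p<\infty$, and it maps the Hardy space $H^1(\Hn)$ into $L^{1,\infty}(\Hn)$.
\end{prior}

We find all of the weak type Orlicz estimates which these operators satisfy.

\begin{theorem}\label{t:orlicz}
On $\Hn$, let $T=S_\Omega$ with $\Omega\not\equiv0$, or let $T=T_K$ with $a\neq2$ and $K^\flat\not\equiv0$. Let $\Phi:[0,\infty)\to[1,\infty)$ be nondecreasing. The inequality
\begin{equation}\label{e:orlicz}
|\{|Tf|>\lambda\}|\lesssim\int\frac{|f|}\lambda\,\Phi\Bigl(\frac{|f|}\lambda\Bigr),\qquad f\in C_c^\infty(\Hn),\ \lambda>0,
\end{equation}
holds if and only if $\Phi(u)\gtrsim\log\log u$ for large $u$.
\end{theorem}

The closest earlier results are Euclidean. Seeger, Tao and Wright \cite{STW} proved weak type $L\log\log L$ bounds for singular Radon transforms on curved hypersurfaces. Very recently, weak type $(1,1)$ was disproved for the Hilbert transform along the parabola in \cite{Parabola}, by comparison with a weighted Radon transform, and for the lacunary spherical maximal operator by Lai and Liu \cite{LaiLiu}, using random densities near line segments. Our counterexamples share these two features. A criterion for weak type $(1,1)$ in the presence of two competing homogeneities, on $\R^d$, is due to Phong and Stein \cite{PS82}.

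\medskip
The proofs have three ingredients.
\begin{enumerate}
\item Lemma~\ref{l:blind} constructs a planar measure whose projection in direction $\theta$ has height about $1/\operatorname{dist}(\theta,\Theta)$, for any finite set $\Theta$. It is a randomized form of the Venetian blind constructions of \cite{Falconer,Sawyer}.
\item The Main Lemma, Lemma~\ref{l:main}, shows that whenever the dilations are not automorphisms, rescaled left translations converge to a commuting family of shears. This places a Radon transform inside every such group.
\item The upper bounds combine an exceptional set with an $L^2$ estimate, following Fefferman \cite{Fefferman}, Christ \cite{ChristRough} and \cite{STW}. The selection in Lemma~\ref{l:select} is a variant of the stopping times of the last two papers. Central cancellation leaves one central frequency for each scale, and then the $L^2$ estimates can be summed without loss.
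\end{enumerate}

\subsection{Notation}
We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on the group, the dilations and the kernel. Convolution on a group is $f*K(x)=\int f(y)K(y^{-1}x)\,dy$. For a measure $\nu$ on $\R^2$, let $R_\theta\nu$ be its image under $(s,b)\mapsto b+\theta s$. Absolutely continuous measures are identified with their densities.

On $\Hn$, the symbol $|z|$ is the Euclidean norm. A \emph{box} is a set $B=B(\rho,h)=\{|z|\le\rho,\ |t|\le h\}$, and we write $\rho_B$, $h_B$ for its dimensions. Note that
\begin{equation}\label{e:product}
B(\rho,h)B(\rho',h')\subset B(\rho+\rho',\,h+h'+\rho\rho').
\end{equation}
Put $\epsilon_B=h/\rho^2$. The box is \emph{thin} if $\epsilon_B\le1$, and \emph{thick} if $\epsilon_B\geq1$. To a thin box we attach a core and a weight,
\[
C_B=B(h/\rho,h),\qquad \omega_B(z,t)=\Bigl(1+\frac{\rho|z|+|t|}h\Bigr)^{-2n-3},
\]
so that $\int\omega_B\lesssim|C_B|=\epsilon_B^{2n}|B|$. A \emph{bump} on $B$ is a smooth function $\kappa$, supported in $B$, with $|\partial_z^\alpha\partial_t^\beta\kappa|\lesssim_{\alpha,\beta}\rho^{-2n-|\alpha|}h^{-1-\beta}$. It is an \emph{atom} if also $\int t^i\kappa(z,t)\,dt=0$ for all $z$ and $0\le i\le n+2$. Fix $\eta\in C_c^\infty(-1,1)$ with $\int\eta=1$ and $\int t^i\eta=0$ for $1\le i\le n+2$. Put $\eta_h=h^{-1}\eta(\cdot/h)$, and let $\eta_0$ be the Dirac mass.

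\section{Lemmas}

The first subsection serves the counterexamples. The other two serve the upper bounds on $\Hn$.

\subsection{Venetian Blinds}

\begin{lemma}\label{l:blind}
Let $\Theta=\{\theta_0<\dots<\theta_L\}\subset[-D/2,D/2]$ and $0<\epsilon\le D$. Let $N\ge(L+8)D/\epsilon$ be an integer, and $\tau=\epsilon N^{-L}/4$. There is a random probability measure $\nu$ on $[0,2]\times[-D,D]$ with this property. If $|\theta|\le D/2$ and $\Delta=\operatorname{dist}(\theta,\Theta)\ge\epsilon$, then $R_\theta\nu$ is a step function, and for every probability measure $\varsigma$ on $[-\tau,\tau]$,
\[
\E\,\bigl|\{R_\theta\nu*\varsigma>1/(4\Delta)\}\bigr|\ge\Delta/12 .
\]
\end{lemma}

\begin{proof}
Put $e_l=(1,-\theta_l)$. Every segment below carries the measure $ds$, where $s$ is the first coordinate. Let $\nu_0$ be the segment $[0,1]e_0$. Suppose that $\nu_l$ is a sum of $N^l$ segments $x+[0,N^{-l}]e_l$. To form $\nu_{l+1}$, replace each of them by its children
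\[
x+(i+\xi)N^{-l-1}e_l+[0,N^{-l-1}]e_{l+1},\qquad 0\le i<N,
\]
where $\xi$ is uniform in $[0,1]$, and is chosen independently for each parent. Take $\nu=\nu_L$. Each child starts on its parent, so $\nu$ has the stated support.

Write $\alpha_l=|\theta-\theta_l|\le D$, and pick $l$ with $\alpha_l=\Delta$. Then $R_\theta\nu_l$ lives on $N^l$ intervals of total length $\Delta$. The later generations, and $\varsigma$, extend each interval by at most $2DN^{-l-1}+\tau$ at either end. Hence
\begin{equation}\label{e:supp}
|\operatorname{supp}(R_\theta\nu*\varsigma)|\le\Delta+4D/N+2N^L\tau\le2\Delta .
\end{equation}

For the $L^2$ norm, take any $l<L$ and condition on $\nu_l$. Write $\ell=N^{-l}$, $\alpha=\alpha_l$, $\beta=\alpha_{l+1}$, and let $g$ be the projection of the children of one parent. It is $1/\beta$ times the sum of the indicators of $N$ intervals of length $\beta\ell/N$, with spacing $\alpha\ell/N$. If $\vartheta$ is the fractional part of $\beta/\alpha$, then
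\[
\|g\|_2^2\le\frac\ell{\beta^2}\sum_{i\in\Z}(\beta-|i|\alpha)_+
=\frac\ell\alpha+\frac{\ell\alpha\vartheta(1-\vartheta)}{\beta^2}
\le\frac\ell\alpha+\ell\Bigl|\frac1\alpha-\frac1\beta\Bigr| .
\]
The last step is an equality for $\beta\le\alpha$, and uses $\alpha\vartheta\le\beta-\alpha$ otherwise. The function $\E g$ has integral $\ell$, and lives on an interval of length $\alpha\ell+\beta\ell/N$. By Cauchy--Schwarz, $\|\E g\|_2^2\ge\ell/\alpha-\ell\beta/(N\alpha^2)$.

On average, the starting points of the children are uniformly distributed on the parent. So the sum of the functions $\E g$, over all parents, is the convolution of $R_\theta\nu_l$ with a probability measure. The variances add, by independence, and we obtain
\[
\E\|R_\theta\nu_{l+1}\|_2^2\le\E\|R_\theta\nu_l\|_2^2+\Bigl|\frac1{\alpha_l}-\frac1{\alpha_{l+1}}\Bigr|+\frac D{N\Delta^2}.
\]
Now $\|R_\theta\nu_0\|_2^2=1/\alpha_0$, and the sequence $1/\alpha_l$ rises to $1/\Delta$ and then falls. Therefore $\E\|R_\theta\nu\|_2^2\le3/\Delta$. By \eqref{e:supp}, the level set in the Lemma carries at least half of the mass of $R_\theta\nu*\varsigma$. Its measure is thus at least $\frac14\|R_\theta\nu\|_2^{-2}$, and Jensen's inequality finishes the proof.
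\end{proof}

We use the Lemma in the following form.

\begin{lemma}\label{l:shells}
Let $W$ be a vector space with dilations $\delta_r$, of homogeneous dimension $Q'$. Let $p\not\equiv 0$ be a real polynomial with $p(\delta_rw)=r^\gamma p(w)$, $\gamma>0$, and let $U\subset W$ be open, bounded and nonempty. There are $\rho>1$ and $c,C>0$ so that this holds for all $J\ge1$. Given a measurable family of probability measures $\varsigma_w$ on $\{|u|\le\exp(-e^{CJ})\}$, there are disjoint sets $U_j\subset\delta_{\rho^j}U$, and a probability measure $\nu$ on $[0,2]\times[-e^{CJ},e^{CJ}]$, with
\begin{equation}\label{e:shells}
\sum_{j=1}^J\bigl|\{(u,w)\in\R\times U_j: R_{p(w)}\nu*\varsigma_w(u)>c\rho^{Q'j}\}\bigr|\ge cJ .
\end{equation}
Moreover, $R_{p(w)}\nu$ is a step function for $w\in\bigcup U_j$.
\end{lemma}

\begin{proof}
At some point of $U$ neither $p$ nor $\nabla p$ vanishes. So the image of $\mathbf 1_U\,dw$ under $p$ dominates a positive multiple of Lebesgue measure on a compact interval $I\not\ni0$. Take $\rho$ so large that the intervals $I_j=\rho^{\gamma j}I$ are disjoint. For $1\le j\le J$, cut $I_j$ into $\lceil\rho^{(\gamma+Q')j}\rceil$ equal pieces, and let $\Theta$ consist of all the endpoints. Let $U_j$ be the set of $w\in\delta_{\rho^j}U$ for which $p(w)$ lies in the middle half of a piece of $I_j$. Then $|U_j|\gtrsim\rho^{Q'j}$, and $\operatorname{dist}(p(w),\Theta)$ is comparable to $\rho^{-Q'j}$ on $U_j$.

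Lemma~\ref{l:blind} applies with $L,D,N,1/\epsilon\le e^{O(J)}$. It shows that each term in \eqref{e:shells} has expectation $\gtrsim1$. Some realization of $\nu$ therefore satisfies \eqref{e:shells}.
\end{proof}

\subsection{$L^2$ Estimates}

In the next two lemmas $B_j=B(2^j,h_j)$, where $h_j=c\,2^{aj}$ with $a,c>0$, and $j$ runs over a finite set of integers. The constants do not depend on that set, nor on $c$. The value $a=2$ is allowed. Thick boxes fall under the classical theory.

\begin{lemma}\label{l:thick}
Let the $B_j$ be thick, and let $\kappa_j$ be bumps on $B_j$ with integral zero. Then $f\mapsto\sum f*\kappa_j$ is of weak type $(1,1)$, and $f\mapsto\sup_k|\sum_{j\ge k}f*\kappa_j|$ is bounded on $L^2$.
\end{lemma}

\begin{proof}
For all $j\in\Z$ put $\tilde B_j=B(2^j,\max(h_j,4^j))$. These sets are symmetric, with $\tilde B_j\tilde B_j\subset\tilde B_{j+O(1)}$ and $|\tilde B_{j+1}|\lesssim|\tilde B_j|$. Their left translates make $\Hn$ a space of homogeneous type. For $u\in\tilde B_k$ and $k\le j$,
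\[
|\kappa_j(ux)-\kappa_j(x)|+|\kappa_j(xu)-\kappa_j(x)|\lesssim2^{-\min(a,1)(j-k)}|B_j|^{-1}.
\]
The Cotlar--Stein lemma gives the $L^2$ bound for $\sum\kappa_j$, which is a Calder\'on--Zygmund kernel on this space. Both claims now follow from \cite[Chap.~I]{Stein}.
\end{proof}

\begin{lemma}\label{l:thin}
Let the $B_j$ be thin, and let $\kappa_j$ be atoms on $B_j$. Then
\begin{gather}
\label{e:TT}
\Bigl\|\sum_jf_j*\kappa_j\Bigr\|_2^2\lesssim\sum_j\frac1{|B_j|}\iint|f_j(y)f_j(y')|\,\omega_{B_j}(y^{-1}y')\,dy\,dy',\\
\label{e:max}
\Bigl\|\sup_k\Bigl|\sum_{j\ge k}f*\kappa_j\Bigr|\,\Bigr\|_2\lesssim\max_j\epsilon_{B_j}^n\,\|f\|_2 .
\end{gather}
Also, for any thin box $B$, any $y$, and any $\phi\ge0$,
\begin{equation}\label{e:cell}
\int\phi(y')\,\omega_B(y^{-1}y')\,dy'\lesssim\sup_x\int_{xC_B}\phi .
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa$ be a bump on a thin box $B=B(\rho,h)$, whose $t$-moments of order at most $n$ vanish. Its Fourier transform in $t$ satisfies $|\partial_z^\alpha\hat\kappa(z,\xi)|\lesssim_A\rho^{-2n-|\alpha|}|h\xi|^{n+1}(1+|h\xi|)^{-A}$ for all $A$. For $u=(\zeta,s)$,
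\[
\Gamma(u):=\int\kappa(x)\overline{\kappa(u^{-1}x)}\,dx
=\iint\hat\kappa(z,\xi)\overline{\hat\kappa(z-\zeta,\xi)}\,e^{2\pi i\xi(s+\frac12[\zeta,z])}\,dz\,d\xi .
\]
Integration by parts in $z$ gains the factor $(1+\rho|\zeta||\xi|)^{-A}$. Integrating in $\xi$ then gives $|\Gamma(u)|\lesssim|B|^{-1}(1+\rho|\zeta|/h)^{-2n-3}$. Since $\Gamma(u)=0$ unless $|s|\le2h+\rho|\zeta|$, we have $|\Gamma|\lesssim\omega_B/|B|$. Thus
\begin{equation}\label{e:single}
\|f*\kappa\|_2^2\lesssim\frac1{|B|}\iint|f(y)f(y')|\,\omega_B(y^{-1}y')\,dy\,dy'\lesssim\epsilon_B^{2n}\|f\|_2^2 .
\end{equation}

Next, suppose that $u_j=h_j\partial_tv_j$, and $\|v_j\|_2+\|u_j\|_2+\|h_j\partial_tu_j\|_2\le A_j$. We claim that
\begin{equation}\label{e:orth}
\Bigl\|\sup_k\Bigl|\sum_{j\ge k}u_j\Bigr|\,\Bigr\|_2^2\lesssim\sum_jA_j^2 .
\end{equation}
Integration by parts gives $|\langle u_j,u_k\rangle|\le2^{-a|j-k|}A_jA_k$, so $u=\sum u_j$ obeys this bound. Let $P_k$ be the centered average in $t$ over an interval of length $h_k$. Then
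\[
\sum_{j\ge k}u_j=P_ku+\sum_{j\ge k}(u_j-P_ku_j)-\sum_{j<k}P_ku_j .
\]
The one-dimensional maximal theorem controls $\sup_k|P_ku|$. The $j$th term in either sum on the right has norm $\lesssim2^{-a|j-k|}A_j$, so these sums are square summable in $k$. This proves \eqref{e:orth}.

Take $u_j=f_j*\kappa_j$, and apply \eqref{e:single} to the three bumps $(h_j\partial_t)^{-1}\kappa_j$, $\kappa_j$, $h_j\partial_t\kappa_j$. This gives \eqref{e:TT}.

For \eqref{e:max}, let $\kappa$ be one of these three bumps, and split $f=f'+f''$ according to whether $|h_j\xi|\le1$ or not. The variable $t$ is central, so
\[
f*\kappa=(h_j\partial_tf')*(h_j\partial_t)^{-1}\kappa+((h_j\partial_t)^{-1}f'')*h_j\partial_t\kappa .
\]
By \eqref{e:single}, we may take $A_j$ to be a multiple of $\epsilon_{B_j}^n\|\min(|h_j\xi|,|h_j\xi|^{-1})\hat f\|_2$. Then \eqref{e:max} follows from \eqref{e:orth}.

Finally, $\omega_B(uu')$ is comparable to $\omega_B(u)$ for $u'\in C_B$, because $h\le\rho^2$. Averaging over $u'$, the left side of \eqref{e:cell} is at most a multiple of $|C_B|^{-1}\int\omega_B(y^{-1}x)\bigl(\int_{xC_B}\phi\bigr)dx$. Now use $\int\omega_B\lesssim|C_B|$.
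\end{proof}

\subsection{A Selection Lemma}

\begin{lemma}\label{l:select}
Let $\mathcal B$ be a finite family of thin boxes, and $0\le f\in L^1(\Hn)$. There are a function $\sigma:\Hn\to\Z\cup\{-\infty\}$ and a set $E$, with $|E|\lesssim\|f\|_1$, so that these two conditions hold.
\begin{enumerate}
\item If $\sigma(y)>-\infty$, then $yB(2^{\sigma(y)},h_B)\subset E$ for some $B\in\mathcal B$ with $\rho_B\ge2^{\sigma(y)}$.
\item For $B\in\mathcal B$, integers $j$ with $2^j\le\rho_B$, and all $x$,
\begin{equation}\label{e:light}
\int_{xC_B}f\,\mathbf 1_{\{\sigma<j\}}\le(2^j/\rho_B+\epsilon_B)|B| .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Run through the integers $j\le\max\log_2\rho_B$ in decreasing order. At stage $j$, look for $x$, and $B\in\mathcal B$ with $\rho_B\geq2^j$, such that the integral of $f$ over the unlabeled part of $xC_B$ exceeds $\vartheta|B|$, where $\vartheta=2^j/\rho_B+\epsilon_B\le2$. If there is such a pair, label that part with $\sigma=j$, and add $xC_BB(2^j,h_B)$ to $E$. Repeat until no such pair remains, and then pass to $j-1$.

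Each step uses mass at least $\min_B\epsilon_B|B|$, so there are finitely many steps in all. Points that are never labeled get $\sigma=-\infty$. Both conditions hold by construction. By \eqref{e:product}, the set added in one step lies in $xB(\vartheta\rho_B,3h_B)$. Its measure is at most $3\vartheta^{2n}|B|\lesssim\vartheta|B|$, and $\vartheta|B|$ is less than the mass used in that step.
\end{proof}

\section{The Main Lemma}

Condition (1) of Theorem~\ref{t:main} implies the other two by the classical theory. The converses rest on this normal form, which is proved in the next section.

\begin{lemma}\label{l:main}
Suppose that some $\delta_r$ is not an automorphism of $G$. Then there are
\begin{enumerate}
\item nonzero vector spaces $\R^m$ and $W$, each with dilations, and a diffeomorphism identifying $G$ with $\R^m\times W$, which preserves measure and intertwines the dilations;
\item a polynomial map $P=(p_1,\dots,p_m):W\to\R^m$, with $p_1$ nonzero and homogeneous of positive degree;
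\item numbers $r_i>0$ and continuous maps $y_i:\R\times\R^m\to G$,
\end{enumerate}
so that as $i\to\infty$, locally uniformly in $(s,b,v,w)$,
\begin{equation}\label{e:shear}
\delta_{r_i}^{-1}\bigl(y_i(s,b)\cdot\delta_{r_i}(v,w)\bigr)\longrightarrow(v-b-sP(w),\,w).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume that (1) fails, and use the coordinates of the Lemma. Let $Q'>0$ be the homogeneous dimension of $W$. Let $\mathcal K$ be either $\{K\}$, for a standard kernel $K$, or $\{r^{-Q}\phi\circ\delta_r^{-1}:r>0\}$, for a nonzero $0\le\phi\in C_c^\infty$. Put $T_{\mathcal K}f=\sup_{K\in\mathcal K}|f*K|$. In the second case $T_{\mathcal K}f\lesssim Mf$. Define
\[
\Omega(w)=\sup_{K\in\mathcal K}\Bigl|\int_{\R^m}K(v,w)\,dv\Bigr|,\qquad w\neq0 .
\]
The integrals converge absolutely, since $Q$ exceeds the homogeneous dimension of $\R^m$. The function $\Omega$ is lower semicontinuous, and homogeneous of degree $-Q'$.

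For the second family, clearly $\Omega\not\equiv0$. We can arrange this for the first as well. Fix $w_0\neq0$, and take nonnegative $\phi_\pm\in C_c^\infty$ of equal integral, positive at $(0,\pm w_0)$ and supported close to these points. Then $K=\int_0^\infty r^{-Q}(\phi_+-\phi_-)\circ\delta_r^{-1}\,dr/r$ is a standard kernel, and $\int K(v,w_0)\,dv>0$.

So it suffices to derive a contradiction from the assumption that $\Omega\not\equiv0$ and that $T_{\mathcal K}$ has a finite weak type $(1,1)$ constant $A$. We pass to the limit three times, each time using Fatou's lemma. First, by mollification, every finite compactly supported measure $\mu$ on $G$ satisfies
\[
\lambda\,|\{x\notin\operatorname{supp}\mu:T_{\mathcal K}\mu(x)>\lambda\}|\le A\|\mu\| .
\]

Second, let $F$ be a finite compactly supported measure on $\R\times\R^m$, and let $\mu_i$ be its image under $(s,b)\mapsto y_i(s,b)^{-1}$. The family $\mathcal K$ is invariant under dilations, so
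\[
r_i^Q\,T_{\mathcal K}\mu_i(\delta_{r_i}x)=\sup_{K\in\mathcal K}\Bigl|\int K\bigl(\delta_{r_i}^{-1}(y_i(s,b)\cdot\delta_{r_i}x)\bigr)\,dF(s,b)\Bigr| .
\]
The rescaling on the left does not change the weak type inequality. If $x=(v,w)$ with $w\ne0$, then by \eqref{e:shear} the argument of $K$ stays away from the origin for large $i$. Let $F_w$ be the image of $F$ under $(s,b)\mapsto b+sP(w)$. We conclude that
\begin{equation}\label{e:limit}
\lambda\,\Bigl|\Bigl\{(v,w):w\neq0,\ \sup_{K\in\mathcal K}\Bigl|\int K(v-v',w)\,dF_w(v')\Bigr|>\lambda\Bigr\}\Bigr|\le A\|F\| .
\end{equation}

Choose a bounded open set $U\subset W\setminus\{0\}$ on which $\Omega\gtrsim1$. Apply Lemma~\ref{l:shells} with $p=p_1$, and with Dirac masses at $0$ for the $\varsigma_w$. Let $F$ be the product of $\nu$, in the variables $(s,b_1)$, with Lebesgue measure on $[-L,L]^{m-1}$. Take $L$ larger than four times the Euclidean norm of $P$ on $U_*=\bigcup U_j$. For $w\in U_*$, the measure $F_w$ has a bounded density. On the slab $\Sigma=\R\times(-L/2,L/2)^{m-1}$, this density is the step function $R_{p_1(w)}\nu(u_1)$.

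For the third limit, apply \eqref{e:limit} to the image of $F$ under multiplication by a large scalar $\Lambda$. Put $v=\Lambda u$, and replace $\lambda$ by $\Lambda^{-m}\lambda$. We obtain the same inequality, in the variables $(u,w)$, for the integrals
\[
\int K(v',w)\,F_w(u-v'/\Lambda)\,dv' .
\]
For almost every $(u,w)\in\Sigma\times U_*$, these tend to $R_{p_1(w)}\nu(u_1)\int K(v',w)\,dv'$ as $\Lambda\to\infty$. After division by $L^{m-1}$, we have
\[
\lambda\,\bigl|\{(u_1,w)\in\R\times U_*:\Omega(w)\,R_{p_1(w)}\nu(u_1)>\lambda\}\bigr|\le2^{m-1}A .
\]
But $\Omega\gtrsim\rho^{-Q'j}$ on $U_j$. Taking $\lambda$ to be a small constant, \eqref{e:shells} gives $A\gtrsim J$ for every $J$. This is the contradiction.
\end{proof}

\section{Proof of Lemma~\ref{l:main}}

For $v\in\mathfrak g$, let
\[
X_v(x)=\frac d{ds}(sv)\cdot x\Big|_{s=0}=v-\tfrac12[x,v]+\cdots,
\]
where the omitted terms involve higher powers of $\operatorname{ad}x$. The flow of $X_v$ consists of left translations. The fields $x\mapsto X_v(-x)$ generate right translations, and so commute with every $X_{v'}$.

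Choose ideals $0=\mathfrak g_0\subset\dots\subset\mathfrak g_d=\mathfrak g$ with $\dim\mathfrak g_k=k$ and $[\mathfrak g,\mathfrak g_k]\subset\mathfrak g_{k-1}$. Put $\mathcal X_k=\{X_v:v\in\mathfrak g_k\}$. For each $x$, the map $v\mapsto X_v(x)$ is unipotent on $\mathfrak g_k$. So the wedge product of any $k$ fields from $\mathcal X_k$ does not depend on $x$.

\smallskip
\emph{The limiting fields.} Put $D_rX(x)=\delta_r^{-1}X(\delta_rx)$. This operation preserves brackets of vector fields, and multiplies each monomial vector field by a power of $r$. Let $r_*$ be $0$ or $\infty$. As $r\to r_*$, the space $D_r\mathcal X_k$ converges to a $k$-dimensional space $\mathcal Y_k$ of polynomial vector fields, which is invariant under every $D_r$. Indeed, choose a basis of $\mathcal X_k$ whose dominant homogeneous parts are linearly independent; these parts span the limit. The following properties pass to the limit.
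\begin{itemize}
\item[(a)] $\mathcal Y_{k-1}\subset\mathcal Y_k$ and $[\mathcal Y_d,\mathcal Y_k]\subset\mathcal Y_{k-1}$.
\item[(b)] The wedge product of any $k$ fields from $\mathcal Y_k$ is constant.
\item[(c)] If $Y,Y'\in\mathcal Y_d$, then $Y$ commutes with $x\mapsto Y'(-x)$.
\item[(d)] Each $Y\in\mathcal Y_d$ is complete. Its time one map $e^Y$ is the limit, locally uniformly in $(Y,x)$, of maps $x\mapsto\delta_r^{-1}(y_r(Y)\cdot\delta_rx)$, with $y_r$ continuous.
\end{itemize}
To see (d), let $Y_r$ be the orthogonal projection of $Y$ onto $D_r\mathcal X_d$, for a fixed inner product. The map $e^{Y_r}$ is a rescaled left translation. The flow of $Y_r$ is a polynomial of degree at most $d$ in time, so the differential operator $Y_r^{d+1}$ annihilates linear functions. The same then holds for $Y^{d+1}$. Both flows are given by their Taylor polynomials of degree $d$ in time, and these converge.

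Call $k$ \emph{regular} if evaluation at the origin is injective on $\mathcal Y_k$. Suppose that $d$ is regular. Then, for each $v$, the unique element of $D_r\mathcal X_d$ with value $v$ at the origin converges as $r\to r_*$. That element is $D_rX_{\delta_rv}$, and its linear part is $-\frac12\delta_r^{-1}[\delta_rx,\delta_rv]$. So the numbers $c_{ij}^lr^{a_i+a_j-a_l}$ stay bounded, where $c_{ij}^l$ are the structure constants of $\mathfrak g$. If this holds for both choices of $r_*$, then $a_i+a_j=a_l$ whenever $c_{ij}^l\neq0$, and the dilations are automorphisms. We may therefore fix $r_*$ so that $d$ is not regular.

\smallskip
\emph{The shear.} Let $k\geq1$ be the first index which is not regular, and put $\mathfrak n=\mathcal Y_{k-1}$. By (a), this is a nilpotent Lie algebra. By (b), evaluation at any point maps $\mathfrak n$ isomorphically onto one fixed subspace $V\subset\mathfrak g$, with constant determinant. The subspace $V$ is invariant under dilations.

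The fields in $\mathcal Y_k$ which vanish at the origin form a $D_r$-invariant line. Let $X$ span it. By (b), $X(x)\in V$ for all $x$. Given a basis $Y_i$ of $\mathfrak n$, we can thus write
\[
X=\sum_ip_iY_i .
\]
The $p_i$ are polynomials, by Cramer's rule. They vanish at the origin, and are not all zero. By (c), they are annihilated by the fields $Y_l(-x)$, which span $V$ at every point. Hence the $p_i$ are constant on cosets of $V$.

Put $P(x)=\sum p_i(x)Y_i\in\mathfrak n$. We claim that $P$ takes its values in the center $\mathfrak z$ of $\mathfrak n$. For $Y\in\mathfrak n$ we have $Yp_i=0$, so $[Y,X]=\sum p_i[Y,Y_i]$. This field vanishes at the origin, and lies in $\mathfrak n$ by (a). It is therefore zero. So, for fixed $x$, the element $[Y,P(x)]$ of $\mathfrak n$ vanishes at the point $x$, and must be zero. This proves the claim.

Identify $\mathfrak z$ with $\R^m$ by a basis of common eigenvectors of the $D_r$, and from now on write $P=(p_1,\dots,p_m)$, ordered so that $p_1\not\equiv0$. Since $X$ is also an eigenvector, $p_1$ is homogeneous. Its degree is positive because $p_1(0)=0$.

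\smallskip
\emph{The coordinates.} Let $S$ be a dilation invariant complement of $V$ in $\mathfrak g$, and let $\mathfrak c$ be a $D_r$-invariant complement of $\mathfrak z$ in $\mathfrak n$. The fields in $\mathfrak n$ are complete, so they generate an action of the simply connected nilpotent group with Lie algebra $\mathfrak n$; see \cite{Palais}. Its orbits are open in the cosets of $V$, and hence equal to them. The cosets are simply connected, and of the same dimension as the group, so the action is free. It follows that
\[
\mathfrak n\times S\longrightarrow\mathfrak g,\qquad(Y,x)\longmapsto e^Yx
\]
is a diffeomorphism. Modulo $V$ it is the identity in $x$. Its derivative in $Y$ is a unipotent map of $\mathfrak n$, followed by evaluation at $e^Yx$. So its Jacobian is constant, and we normalize the measure on $S$ to make it one.

We also have $\delta_re^Yx=e^{D_r^{-1}Y}\delta_rx$. Evaluation at the origin conjugates $D_r^{-1}$ on $\mathfrak n$ to $\delta_r$ on $V$, so the maps $D_r^{-1}$ are dilations on $\mathfrak z$ and on $\mathfrak c$. With $W=\mathfrak c\times S$, this gives part (1) of the Lemma. The map $P$ depends only on the coordinate in $S$, which gives part (2).

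On the coset $x+V$, the field $X$ agrees with the central field $P(x)$. So, for $s\in\R$ and $b\in\mathfrak z$, the map $e^{-sX-b}$ is
\[
(v,w)\longmapsto(v-b-sP(w),w)
\]
in these coordinates. Part (3) and \eqref{e:shear} now follow from (d). \qed

\section{Proof of Theorems~\ref{t:heis} and \ref{t:orlicz}}

\subsection{The Lower Bounds}
We show that \eqref{e:orlicz} forces $\Phi(u)\gtrsim\log\log u$. With $\Phi\equiv1$, this also gives the necessity in Theorem~\ref{t:heis}.

Let $T=S_\Omega$. After multiplying $\Omega$ by a constant, we can find a ball $U\subset\R^{2n}$ of radius one, such that the concentric ball of radius four avoids the origin and has $\operatorname{Re}\Omega\geq1$ on it. Fix a unit vector $e_1$, and put $p(z)=\frac12[e_1,z]$. We use Lemma~\ref{l:shells} with $W=\R^{2n}$ and $Q'=2n$.

Let $\phi$ be a smooth probability density on $\R^{2n+1}$, adapted to the Euclidean ball of radius $\exp(-e^{C'J})$ about the origin, with $C'$ large. For $z\in\bigcup_{j=1}^J\rho^jU$, let $\varsigma_z$ be the image of $\phi$ under $(\zeta,t)\mapsto t+\frac12[\zeta,z]$. These measures have the support required in Lemma~\ref{l:shells}, which supplies $\nu$ and $U_j$.

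Let $f$ be the Euclidean convolution of $\phi$ with the image of $\nu$ under $(s,b)\mapsto(se_1,b)$. Then $f$ is a smooth probability density, supported in $\{|\zeta|\le3\}$, with $\|f\|_\infty\le\exp(e^{O(J)})$. For $z\in U_j$,
\[
\operatorname{Re}S_\Omega f(z,t)\geq\rho^{-2nj}\int f(\zeta,t-\tfrac12[\zeta,z])\,d\zeta=\rho^{-2nj}\,R_{p(z)}\nu*\varsigma_z(t).
\]
By \eqref{e:shells}, $|S_\Omega f|>c$ on a subset of $\{|z|>3\}$ of measure at least $cJ$. So \eqref{e:orlicz} gives $J\lesssim\Phi(\exp(e^{O(J)}))$ for all $J$. As $\Phi$ is monotone, this is the claim.

Now let $T=T_K$. The inequality \eqref{e:orlicz} is invariant under the automorphisms $(z,t)\mapsto(rz,r^2t)$. It therefore holds uniformly for the kernels
\[
r^{2n+2}K(rz,r^2t)=NK(z,Nt),\qquad N=r^{2-a}.
\]
Since $a\neq2$, we can let $N\to\infty$. For $f$ as above, and $|z|>3$, the convolutions converge pointwise to $S_\Omega f$, with $\Omega=K^\flat$. By Fatou's lemma, the previous argument applies.

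\subsection{Central Cancellation}

\begin{lemma}\label{l:central}
Let $a\ne2$. Let $\kappa_j$ be finitely many bumps on $B_j=B(2^j,h_j)$, $h_j=c\,2^{aj}$, with $\int\kappa_j(z,t)\,dt=0$ for all $z$. Then $f\mapsto\sum f*\kappa_j$ is of weak type $(1,1)$, uniformly in $c$ and in the set of indices.
\end{lemma}

\begin{proof}
Suppose first that the $\kappa_j$ are atoms. By Lemma~\ref{l:thick}, we may assume that all the $B_j$ are thin. Take $f\ge0$, and level one. Apply Lemma~\ref{l:select} to the family $\{B_j\}$, and put $f_j=f\mathbf 1_{\{\sigma<j\}}$. Since $h_j$ increases with $j$, each function $(f-f_j)*\kappa_j$ vanishes off $E$.

In \eqref{e:TT} we may, by symmetry, restrict to $\sigma(y')\le\sigma(y)$. Then \eqref{e:cell} and \eqref{e:light} give
\[
\Bigl\|\sum_jf_j*\kappa_j\Bigr\|_2^2\lesssim\int f(y)\sum_{j>\sigma(y)}\bigl(2^{\sigma(y)-j}+\epsilon_{B_j}\bigr)\,dy\lesssim\|f\|_1 .
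\]
(If $\sigma(y)=-\infty$, we let the integer in \eqref{e:light} tend to $-\infty$.) The last step holds because the numbers $\epsilon_{B_j}=c\,2^{(a-2)j}$ are at most one, and $a\neq2$. Chebyshev's inequality completes this case.

In general, write $\kappa_j=\sum_{i\ge0}2^{-i}\kappa_j^i$, where, with convolution in $t$ alone,
\[
\kappa_j^0=\kappa_j-\kappa_j*\eta_{h_j},\qquad\kappa_j^i=2^i\kappa_j*(\eta_{2^{i-1}h_j}-\eta_{2^ih_j}).
\]
Each $\kappa_j^i$ is an atom on $B(2^j,2^{i+1}h_j)$, as the vanishing integral of $\kappa_j$ in $t$ compensates for the factor $2^i$. Apply the first case for each $i$, at a level comparable to $2^{i/2}$, and sum.
\end{proof}

Fix a smooth function $\chi$ of the gauge, compactly supported in $B(1,1)\setminus\{0\}$, with $\sum_j\chi\circ\delta_{2^j}=1$ off the origin. For $\phi\in C_c^\infty(\Hn\setminus\{0\})$ put $\phi_j=2^{-Qj}\phi\circ\delta_{2^{-j}}$. Suppose that $\int\phi=0$, and that $\sum\phi_j=K$ off the origin. Then the series converges as a distribution. Its difference from $\textup{p.v.}\,K$ is supported at the origin, and is a multiple of the Dirac mass, by homogeneity under $\delta_2$. So, to bound $T_K$, it is enough to bound finite sums of the $\phi_j$ uniformly.

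\begin{proof}[Proof of the sufficiency in Theorem~\ref{t:heis}]
If $K^\flat\equiv0$, the two expressions
\[
H(z,t)=\int_{-\infty}^tK(z,s)\,ds=-\int_t^\infty K(z,s)\,ds
\]
agree for $z\neq0$. Together they define a function which is smooth off the origin and homogeneous of degree $-2n$, with $\partial_tH=K$. Take $\phi=\partial_t(\chi H)$, and apply Lemma~\ref{l:central}.
\end{proof}

\subsection{The $L\log\log L$ Bound}
It remains to prove \eqref{e:orlicz} with $\Phi(u)=\log_2\log_2(4+u)$. For $T_K$, take $\phi=\chi K$, $\psi(z)=\int\phi(z,t)\,dt$, and $h_j=2^{\lfloor aj\rfloor}$. Put
\[
\mu_j=\psi_j\otimes\eta_{h_j},\qquad\psi_j(z)=2^{-2nj}\psi(2^{-j}z).
\]
Lemma~\ref{l:central} applies to the bumps $\phi_j-\mu_j$. Since $\int\psi=0$, Lemma~\ref{l:thick} applies to those $\mu_j$ with $h_j\ge4^j$. The operator $S_\Omega$ is itself a sum of such $\mu_j$, with $h_j=0$, and with $\psi$ a smooth dyadic piece of $\Omega$.

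In both cases, we are left with a finite set of indices $j$, on which $h_j$ is nondecreasing and $h_j=4^j2^{-\ell_j}$, with $1\le\ell_j\le\infty$. We must show, for bounded integrable $f\ge0$, that
\begin{equation}\label{e:goal}
\Bigl|\Bigl\{\Bigl|\sum_jf*\mu_j\Bigr|>1\Bigr\}\Bigr|\lesssim\int f\log_2L,\qquad L=\log_2(4+f).
\end{equation}

Write $\mu_j=\sum_{0\le\ell\le\ell_j}\kappa_{j,\ell}$, where
\[
\kappa_{j,0}=\psi_j\otimes\eta_{4^j},\qquad\kappa_{j,\ell}=\psi_j\otimes(\eta_{4^j2^{-\ell}}-\eta_{4^j2^{1-\ell}}).
\]
For $\ell\ge1$, the function $\kappa_{j,\ell}$ is an atom on the thin box $B_{j,\ell}=B(2^j,4^j2^{1-\ell})$. So is its adjoint kernel $\overline{\kappa_{j,\ell}(x^{-1})}$. Use Lemma~\ref{l:thick} for $\ell=0$, and sum \eqref{e:max} over $\ell\ge1$. We find that $u\mapsto\sup_k|\sum_{j\ge k}u*\mu_j^*|$ is bounded on $L^2$, where $\mu_j^*$ is the adjoint kernel. By duality and summation by parts,
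\begin{equation}\label{e:dual}
\Bigl\|\sum_jg_j*\mu_j\Bigr\|_2\lesssim\|g\|_2\qquad\text{if }0\le g_j\le g\text{ and }g_j\text{ is nondecreasing in }j .
\end{equation}

Make a Calder\'on--Zygmund decomposition at height one, relative to the automorphic dilations \cite[Chap.~I]{Stein}. It gives disjoint sets $I\subset x_IB(2^{r(I)},4^{r(I)})$, $r(I)\in\Z$, each comparable in measure to the box containing it, with $\int_If\lesssim|I|$ and $\sum|I|\lesssim\|f\|_1$. Off these sets $f\lesssim1$, and that part of $f$ is handled by \eqref{e:dual}. So assume that $f$ lives on $\bigcup I$, and put $r(y)=r(I)$ for $y\in I$.

Apply Lemma~\ref{l:select} to the boxes $B_{j,\ell}$ with $1\le\ell\le\min(\ell_j,\sup L)$, and put $q=\max(r,\sigma)$. We split the pairs $(y,j)$ into three ranges.

First, let $j\le q(y)$. The measure $\mu_j$ lives on $B(2^j,h_j)$. If $j\le\sigma(y)$, then $yB(2^j,h_j)\subset E$, because each $B_{k,\ell}$ with $k\ge j$ has height at least $h_k\ge h_j$. If $j\le r(y)$ and $y\in I$, then $yB(2^j,h_j)\subset x_IB(2^{r(I)+1},4^{r(I)+1})$. So this range contributes only on a set of measure $\lesssim\|f\|_1$.

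Second, the range $q<j\le q+5\log_2L$ contributes a function of $L^1$ norm $\lesssim\int f\log_2L$.

The third range is $\sum f_j*\mu_j$, where $f_j=f\mathbf 1_{\{j>q+5\log_2L\}}$. Let $g_j$ and $g$ be obtained by averaging $f_j$ and $f$ over each $I$. Then $\|g\|_2^2\lesssim\|f\|_1$, and \eqref{e:dual} controls $\sum g_j*\mu_j$. The function $b_j=f_j-g_j$ has integral zero on each $I$, and vanishes there unless $j>r(I)$. Left translation by an element of $B(2^r,4^r)$, with $r<j$, moves points of $\operatorname{supp}\kappa_{j,\ell}$ by at most $2^r$ in $z$, and by $O(2^{r+j})$ in $t$. Hence
\[
\|(b_j\mathbf 1_I)*\kappa_{j,\ell}\|_1\lesssim2^{\ell+r(I)-j}\int_If .
\]
The terms with $j-r(I)\ge2\ell$ therefore have total $L^1$ norm $\lesssim\|f\|_1$.

For the remaining terms, fix $\ell\ge1$, and put $b_{j,\ell}=b_j\mathbf 1_{\{j-r<2\ell\}}$. At most $2\ell$ values of $j$ occur for each $I$, so $\sum_j\|b_{j,\ell}\|_1\lesssim\ell\|f\|_1$. We claim that, with $B=B_{j,\ell}$ and $\ell\le\ell_j$,
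\[
\sup_x\int_{xC_B}|b_{j,\ell}|\lesssim\ell^{-5}|B| .
\]
Indeed, $g_j+f_j\mathbf 1_{\{L\le\ell\}}\lesssim2^\ell$, and $2^\ell|C_B|\lesssim2^{-\ell}|B|$. The function $f_j\mathbf 1_{\{L>\ell\}}$ lives on $\{\sigma<j-5\log_2\ell\}$, so \eqref{e:light} bounds its integral by a multiple of $(\ell^{-5}+2^{-\ell})|B|$. From the claim, \eqref{e:TT} and \eqref{e:cell}, we get
\[
\Bigl\|\sum_{j:\ \ell_j\geq\ell}b_{j,\ell}*\kappa_{j,\ell}\Bigr\|_2^2\lesssim\ell^{-5}\sum_j\|b_{j,\ell}\|_1\lesssim\ell^{-4}\|f\|_1 .
\]
The norms are summable in $\ell$. Chebyshev's inequality now gives \eqref{e:goal}, and Theorem~\ref{t:orlicz} is proved. \qed

\end{document}
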